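\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\calr}{\mathcal R}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{An upper bound on the dimension of the chaotic set in Novikov's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $M$ be a connected closed orientable surface embedded in $\TT^3=\RR^3/\ZZ^3$, and let $\wt M$ be its preimage in $\RR^3$. A direction $H\in\RR P^2$ is \emph{chaotic} for $M$ if some connected component of a section of $\wt M$ by a plane $H\cdot p=\mathrm{const}$ lies in no strip of finite width. We write $\mathcal C(M)$ for the set of these directions.

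Novikov \cite{nov} raised the study of such sections in 1982, as a model for electrons in a metal under a magnetic field. Zorich \cite{zor} treated nearly rational directions. Dynnikov \cite{d97,d99} constructed chaotic examples and showed that a generic direction is chaotic on at most one level of a periodic function. So $\mathcal C(M)$ is null for almost every level (see also \cite{dl99}). This says nothing about a given surface, and in particular about those with a symmetry exchanging their two sides, where chaos is most abundant. Maltsev and Novikov \cite{mn} conjectured that the chaotic directions have Hausdorff dimension less than two. The form of the conjecture for an arbitrary fixed surface is recorded in \cite[Conjecture 4.1]{pr}.

The best understood case is the polyhedron $\{4,6\,|\,4\}$, for which De Leo and Dynnikov \cite{dd} identified the exceptional set with copies of the Rauzy gasket. Its dimension was shown to be less than $2$ by Avila, Hubert and Skripchenko \cite{ahs}, and at most $1.7415$ by Pollicott and Sewell \cite{ps}. It was then expressed as an affinity exponent \cite{jlpx,jur} and computed to be $1.6853\ldots$ \cite{dl26}. For generic centrally symmetric functions with levels of genus at most three, measure zero is a theorem of Dynnikov, Hubert, Mercat, Paris-Romaskevich and Skripchenko, announced in \cite[Theorem 2.8]{dmn} and \cite{pr}. These results rest on explicit renormalisation algorithms in genus three. We prove the conjecture for every smooth surface.

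\begin{thm}\label{main}
For each $g$ there is $\kappa(g)>0$ such that every $C^\infty$ surface $M\subset\TT^3$ of genus at most $g$ satisfies
$$\dim_H\mathcal C(M)\le 2-\kappa(g).$$
\end{thm}

No symmetry or genericity is assumed. The theorem applies, for example, to all embedded triply periodic minimal surfaces and to all nonsingular level sets of trigonometric polynomials. The proof also lets the level vary with the direction. Say that $H$ is \emph{simple} for $M$ if the critical points of $H\cdot p$ on $\wt M$ are nondegenerate and have distinct values.

\begin{thm}\label{functions}
Let $f:\TT^3\to\RR$ be any $C^\infty$ function. The directions which are simple and chaotic for some component, of genus at most $g$, of some regular level of $f$ form a set of dimension at most $2-\kappa(g)$.
\end{thm}

The idea is as follows. Each saddle of the height function carries a charge $\pm1$. If no section has a closed curve, the charges cancel in every region, up to a boundary term. Near a rational direction the charges separate into layers, which opens a gap in the chaotic set. This develops the arguments of Zorich and Dynnikov at rational directions. The main task is to find such gaps at a positive proportion of scales, in coordinates that depend on the direction. As in the nondivergence theorems of \cite{kms,mw}, we let the direction move along a line.

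Section 2 reduces both theorems to one statement about families of surfaces. Section 3 attaches a plane graph to each scale, and section 4 singles out the scales at which this graph has bounded geometry. Section 5 produces the gaps. Section 6 contains two covering lemmas, which section 7 uses to bound the dimension on a line. Section 8 passes from lines to the plane. One topological proposition is proved in the appendix.

\section{A formal statement}

Write points of $\RR^3$ as $p=(p',p_3)$. For $h\in\RR^2$ we call $z_h(p)=h\cdot p'+p_3$ the \emph{height}, and we draw sections in $\RR^2$ using $p\mapsto p'$.

\begin{definition}[Reduced families]
A reduced family with $k$ saddles is a smooth family of closed orientable surfaces $S_h\subset\TT^3$, for $h$ near a closed disc $U$, such that $\wt S_h$ is connected and $z_h$ has exactly $k$ critical points on $\wt S_h$ modulo $\ZZ^3$, all nondegenerate saddles. Its exceptional set $E$ is the Borel set of $h\in U$ for which
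\begin{enumerate}
\item[(E1)] distinct saddles of $\wt S_h$ have distinct heights;
\item[(E2)] no section contains a closed curve;
\item[(E3)] some component of some section lies in no strip.
\end{enumerate}
\end{definition}

Colour the two sides of $\wt S_h$ black and white. The \emph{charge} $\eps(P)$ of a saddle is $+1$ if the black side is below $P$, and $-1$ otherwise.

\begin{thm}\label{long}
There is $\kappa_k>0$ such that $\dim_H E\le2-\kappa_k$ for every reduced family with $k$ saddles.
\end{thm}

\begin{proof}[Deduction of Theorems \ref{main} and \ref{functions}]
We discard the directions that annihilate a nonzero lattice vector, a set of dimension one. For fixed $M$ the non-simple directions also have dimension at most one. Indeed, this holds for the critical values of the Gauss map \cite[3.4.3]{fed}. Near a regular value, the difference of the heights of two distinct critical points has nonzero gradient wherever it vanishes.

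Let $H$ be simple and chaotic for a component $M$ of $f^{-1}(c)$. For Theorem \ref{main}, $f$ is a defining function near $M$ and $c$ is fixed. We use Dynnikov's reduction \cite{d97}. The sections foliate $M$, and the chaotic curve lies over a minimal component $M_0$. The image $\Lambda$ of $H_1(M_0)$ in $\ZZ^3$ has rank three, since otherwise each lift of $M_0$ would lie in a slab.

As $H$ is simple, each boundary curve of $M_0$ is a loop at one saddle and lifts to a closed plane curve. The disc inside this curve contains no unbounded leaf, so it misses $\wt M_0$. Attach these discs to $M_0$. Near each of them the sections consist of one arc, which goes round the disc on one side of the critical level and passes it by on the other. Smooth the surface so that these arcs vary by an isotopy. We obtain a closed surface $S$, whose critical points are the $k\le2g-2$ saddles of $M_0$ with four unbounded separatrices.

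The loops persist, so the construction extends smoothly to nearby pairs $(H',c')$. If one of the $k$ saddles again lies in a minimal component with $k$ such saddles, then the new surface has no closed leaves. Hence countably many local families account for all simple chaotic pairs. Keep one component of $\wt S$, and change coordinates linearly so that $\Lambda=\ZZ^3$ and $H=(h,1)$. For fixed $c$ this is a reduced family, and Theorem \ref{main} follows.

For Theorem \ref{functions} it remains to express $c$ in terms of $h$. We use the mean Euler characteristic, as in \cite{d99}. Let the black side be that of smaller $f$, and let $\alpha$ be the angle of the tangent to the oriented sections. By Gauss--Bonnet, $\frac1{2\pi}\int_S d\alpha\wedge dz$ is, up to sign, the mean Euler characteristic of the black region per unit area. It vanishes if there are no closed curves. The index of $\alpha$ at a saddle is its charge, up to a global sign. So Stokes' theorem gives
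$$\sum_{i=1}^k\eps(P_i)z_h(P_i)=z_h(n)\qquad\text{for some }n\in\ZZ^3,$$
where the $P_i$ represent the saddles. The $c$-derivative of the left side is $\sum_i|\partial f/\partial p_3(P_i)|^{-1}>0$. Thus $c$ is locally one of countably many smooth functions of $h$, and each gives a reduced family.
\end{proof}

\section{Graph estimates}

Fix a reduced family and a unit vector $\xi\in\RR^2$, and put $x=\xi\cdot p'$ and $y=\xi^\perp\cdot p'$. The coordinates $(x,y,z)$ preserve volume. Until section 8 we restrict $h$ to a line $h_0+t\xi$, and $t,t'$ denote points of $E$ on it. Note that $z_{t'}=z_t+(t'-t)x$. The constants $C$, $c$ and those implied by $\lesssim$ depend only on $k$, unless we say otherwise. Logarithms are to base $2$.

Choose small neighbourhoods of the saddles, equivariantly, and mark a point in each of the four sectors of each one. We call these points \emph{corners}. There is $w_*>0$ such that, for any interval $I$ of length at most $w_*$, the projection of $\wt S\cap\{z\in I\}$ to $\RR^2$ is a thin neighbourhood of a four-valent plane graph $\Ga(I)$. We call $|I|$ its \emph{scale}.
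\begin{itemize}
\item The vertices are the saddles with height in $I$.
\item The edges are arcs of a section, at any level in $I$, running from one vertex to the next. Each lies in a saddle-free band of height $|I|$. Edges are finite, since the foliation is minimal by (E1) and (E2).
\item The faces are the components of the set of $p'$ over which $\{z\in I\}$ misses $\wt S$. A face is black or white, and grows as $I$ shrinks.
\end{itemize}
If $I\subset I'$, then $\Ga(I)$ is obtained from $\Ga(I')$ by smoothing the vertices above $I$ in one way and those below $I$ in the other. An arc \emph{passes} a saddle if it runs through its neighbourhood at a height within $w_*$ of it. Each of the two adjacent faces then contains a corner of that saddle.

Slide an interval of length $w$ past a given saddle. The edge along a given separatrix changes only when a vertex at its far end enters or leaves the interval. Modulo $\ZZ^3$ there are $2k$ such events, each affecting four edges. So the edges of scale $w$ fall into at most $C$ \emph{types} modulo $\ZZ^3$.

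A vector $n\in\ZZ^3\setminus\{0\}$ is an \emph{overlap} of a face $F$ of $\Ga(I)$ if $F$ meets its translate $F+n$, which is a face of $\Ga(I+z(n))$.

\begin{lemma}[Overlap Lemma]\label{overlap}\leavevmode
\begin{enumerate}
\item[(a)] The overlaps of a face of $\Ga(I)$ with $|z(n)|<|I|/2$ are all parallel.
\item[(b)] The overlaps with $|z(n)|\le w/3$ of all faces of scale $w$ have at most $C$ directions.
\item[(c)] Every face is a bounded disc, and $\Ga(I)$ is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose $n,n'$ are independent overlaps of this kind. Changing signs, assume $z(n)>0>z(n')$. Choose a bi-infinite sequence $n_j$, with steps $n$ or $n'$, such that $|z(n_j)|\le\max(z(n),-z(n'))$. The chain of faces $F+n_j$ contains a bi-infinite path that follows a straight line at bounded distance and misses $\wt S$ at all levels of some interval. By (E1), every level has lattice translates of this path arbitrarily far out on both sides. This contradicts (E3).

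(b) Let $P$ be a vertex of $F$. Then $I$ contains an interval $I'$ of length $3w/4$ with endpoints in $z(P)+\frac w4\ZZ$, and $F$ lies in a face of $\Ga(I')$ containing a corner of $P$. Modulo $\ZZ^3$ there are at most $C$ such faces. Apply (a) to each.

(c) Two corners of $F$ in the same $\ZZ^3$-orbit differ by an overlap. By (a) and (E1), $F$ has finitely many vertices. By (E2), $\Ga(I)$ has no bounded component. Both claims follow.
\end{proof}

\begin{definition}[Widths and periods]
A \emph{period} of scale $w$ is an overlap, with $|z(n)|\le w/10$, of a face of scale $w$. Let $\De(w)$ be the largest $x$-extent of an edge of scale at least $w$, or $C_0$ if that is larger. For $w_s=2^{-s}$ and $s\ge s_*$, where $w_{s_*}\le w_*/8$, put
$$\De_s=\De(w_s),\qquad g_s=\log\frac{\De_{s+1}}{\De_s},\qquad r_s=\log\frac{\De_s}{w_s},\qquad \Psi_s=\De_sw_s,$$
$$\la_s=\frac{w_s}{\De_s}\max\Big\{\Big|\frac{x(n)}{z(n)}\Big|\;:\;n\text{ a period of scale }w_{s+1}\Big\}.$$
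An empty maximum is zero.
\end{definition}

Here $C_0$ depends on the family. It is large compared with the size of the saddle neighbourhoods and the speed at which $S_h$ moves. Note that $r_{s+1}-r_s=1+g_s\ge1$.

\begin{lemma}[Growth estimate]\label{growth}
Every face of scale $w_{s+1}$ has $x$-extent $\lesssim(1+\la_s)\De_s$. In particular $g_s\le\log(1+\la_s)+C$.
\end{lemma}

\begin{proof}
Let $F$ be a face of $\Ga(I)$, and take $I^+\supset I$ of length $w_s$. The boundary of $F$ is a closed walk in $\Ga(I^+)$, which picks up a new corner in $F$ at each step. Sort these corners into at most $C$ classes, by $\ZZ^3$-orbit and by height in bins of length $w_s/20$. Two corners in a class differ by a period, so their $x$-coordinates differ by at most $\la_s\De_s$. To go from one corner to another, jump to the last intervening corner of the current class, take one edge, and repeat. This uses at most $C$ jumps and $C$ edges.
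\end{proof}

\begin{lemma}[Persistence estimate]\label{persist}
Suppose $|t'-t|\le cw/\De_t(w)$, with $c$ small. Then each edge of scale $2w$ for $t'$ runs along part of an edge of some $\Ga_t(I)$ with $|I|=w$. Its ends are vertices of $\Ga_t(I^+)$, where $I^+\supset I$ has length $3w$.
\end{lemma}

\begin{proof}
Identify the two surfaces by an isotopy of size $O(|t'-t|)$. The course of an edge is determined by whether the saddles it passes lie above, in or below the interval. Within $x$-distance $\De_t(w)$ of the initial vertex, the heights of saddles for $t$ and $t'$ agree to within $w/4$, after adding a common constant. Let $I$ be the middle half of the interval used for $t'$, and let $I^+$ be concentric with it. Then the edge for $t'$ follows the edge of $\Ga_t(I)$ until it stops, and it stops no later than that edge does.
\end{proof}

Fix an integer $m_0=m_0(k)$ with $2^{-m_0}\le c$. Put $d_s=\lceil r_s\rceil+m_0$, and let $J_s(t)$ be the dyadic interval of length $2^{-d_s}$ containing $t$. For $t'\in J_s(t)$, Lemma \ref{persist} gives $\De_{t'}(2w_s)\le2\De_t(w_s)$, that is, $r_{s-1}(t')\le r_s(t)$. Consequently
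\begin{equation}\label{sync}
J_s(t)=J_{s'}(t')\quad\Longrightarrow\quad|s-s'|\le1 .
\end{equation}

\begin{lemma}[Resonance estimate]\label{resonance}
For each dyadic interval $J$ there is a set $Z_J$ of at most $C$ points such that, whenever $J_s(t)=J$ and $\la_s(t)>0$,
$$\operatorname{dist}(t,Z_J)\le 2^{-r_s(t)}/\la_s(t).$$
\end{lemma}

\begin{proof}
Write $w=w_s$. Let the period $n$, of a face $F$ of $\Ga(I)$, attain the maximum in $\la_s$. The parameter at which $z(n)$ vanishes is at distance $2^{-r_s}/\la_s$ from $t$, and depends only on the direction of $n$. So it suffices to bound the number of directions arising from $J$.

Choose $I'\subset I\cap(I+z(n))$ of length $w/4$, and $I^+\supset I\cup(I+z(n))$ of length $w$. The face $F'$ of $\Ga(I')$ containing $F\cup(F+n)$ has two corners, at vertices of $\Ga(I^+)$, that differ by $n$. Sort the corners on its boundary walk as in Lemma \ref{growth}. Either the walk has at most $C$ steps, or two corners of one class occur within $C$ steps. In both cases we get an overlap $n'$ of $F'$, with $|z(n')|\le w/20$, whose two corners are joined in $F'$ by a path of $x$-extent $\lesssim\De_s$. By Lemma \ref{overlap}(a), $n'$ is parallel to $n$.

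Fix $t^*\in J\cap E$ once and for all. If $c$ is small, then as in Lemma \ref{persist} this path lies in a face of scale $w/5$ for $t^*$, and $|z_{t^*}(n')|\le w/15$. Now apply \eqref{sync} and Lemma \ref{overlap}(b) at $t^*$.
\end{proof}

\section{Regular scales}

For $L\ge10$, call $s$ \emph{$L$-untwisted} if every period of scale $w_s$ has $|z(n)|\ge w_s/L$. The pigeonhole principle then gives, for $w_s\le w'\le w_*$:
\begin{equation}\label{count}
\begin{array}{c}\text{an edge or face boundary of scale at least $w_s$ passes}\\ \text{$\lesssim Lw'/w_s$ saddles within height $w'$ of it.}\end{array}
\end{equation}

\begin{definition}[Regular scales]
We call $s$ \emph{$L$-regular} if it is $L$-untwisted and there are real numbers $a$, $b$, and $\psi_{[P]}$ (one for each orbit of saddles) such that the coordinates
$$\Phi_s=\Big(\frac x{\De_s},\ \eta_s,\ \frac z{w_s}\Big),\qquad \eta_s(P)=\Psi_s\big(y(P)-ax(P)-bz(P)-\psi_{[P]}\big),$$
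satisfy (R1) below, and if also (R2) holds.
\begin{enumerate}
\item[(R1)] $\Phi_s$ changes by at most $L$ along each edge of scale $2w_s$ or $3w_s$.
\item[(R2)] $\ZZ^3$ has a basis $e_1,e_2,e_3$ such that each saddle $P$ is joined to each $P+e_i$ by at most $L$ edges of scale $2w_s$.
\end{enumerate}
\end{definition}

In (R2) the edges may come from different intervals. For a pair of saddles $v=(P,P')$, taken modulo simultaneous translation, we write $\Phi_s(v)=\Phi_s(P)-\Phi_s(P')$, and similarly $x(v)$, $z(v)$ and so on. The linear part of $\Phi_s$ sends $\ZZ^3$ to a unimodular lattice with a basis of length at most $L^2$. Hence $P$ and $P'$ are joined by $\lesssim_L1+|\Phi_s(v)|$ edges of scale $2w_s$.

\begin{lemma}[Basis Lemma]\label{basis}
Suppose $s$ is $D$-untwisted, and write $w=w_s$. There are a basis $e_1,e_2,e_3$ of $\ZZ^3$, satisfying (R2) with a constant depending only on $D$ and $k$, and representatives $P_i$ of the saddles, such that every edge of scale $2w$ or $3w$ joins some $P_i+n$ to some $P_j+n'$ with $\|n-n'\|\lesssim_D1$ in this basis.

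If moreover the vectors $(x(e_i)/\De_s)_i$ and $(z(e_i)/w)_i$ have a cross product of length at least $\delta$, then $s$ is $L$-regular for some $L=L(D,\delta,k)$.
\end{lemma}

\begin{proof}
Let $A$ be the abelian group generated by the oriented edge types of scales $2w$, $3w$ and $4w$, with the following relations. The boundary of each face of scale $4w$ is zero. Each edge of $\Ga(I)$ equals the walk it makes in $\Ga(I')$, for $I'\supset I$ of length $4w$. By \eqref{count} the relations have length $\lesssim D$, so the presentation belongs to a finite list.

Put $I_j=[jw,(j+4)w]$. By Lemma \ref{overlap}(c), the tautological $A$-valued cochain has a potential on $\Ga(I_j)$. The potentials for $j$ and $j+1$ differ by a constant on the connected graph $\Ga(I_j\cap I_{j+1})$. So they glue to a function $\phi$ on all saddles. Every interval of length at most $3w$ lies in some $I_j$, so $\phi$ is a potential for all edges of scales $2w$ and $3w$. These edges connect all saddles. Hence $\phi(P+n)-\phi(P)$ is independent of $P$ and additive in $n$.

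It follows that a cycle of such edges in the quotient graph has zero displacement in $\ZZ^3$ if and only if it vanishes in $A$. So there are finitely many possibilities for the kernel of the displacement map. This map is onto already on cycles of scale $2w$. For each possibility, choose a basis among such cycles, and choose the $P_i$ along a spanning tree of scale $2w$. This proves the first claim.

For the second, complete $x/\De_s$ and $z/w$ by a third linear functional, bounded on the basis, so that the determinant equals that of $(x,y,z)$. It has the form $\Psi_s(y-ax-bz)$. Choose the $\psi_{[P]}$ so that $\eta_s(P_i)=0$.
\end{proof}

\begin{lemma}[Comparison estimate]\label{compare}
Let $s<s'$ be $L$-regular. Then $\Psi_{s'}\lesssim_L\Psi_s$. If $|x(v)|\le\De_{s'}$ and $|z(v)|\le w_{s'}$, then
$$\Big|\frac{\eta_s(v)}{\Psi_s}-\frac{\eta_{s'}(v)}{\Psi_{s'}}\Big|\lesssim_L\frac{\De_{s'}}{\De_s}\cdot\frac1{\Psi_{s'}}.$$
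\end{lemma}

\begin{proof}
By \eqref{count}, an edge of scale $w_{s'}$ or $2w_{s'}$ consists of $\lesssim_L2^{s'-s}$ edges of scale $2w_s$. This gives the first claim. It also gives the displayed inequality when $v$ is an edge of scale $2w_{s'}$, because $2^{s'-s}/\Psi_s=(\De_{s'}/\De_s)/\Psi_{s'}$.

The difference inside the modulus has the form $a'x(v)+b'z(v)+\psi'_{[P]}-\psi'_{[P']}$. By (R2) it obeys the required bound on the basis for $s'$. Hence so do $|a'|\De_{s'}$ and $|b'|w_{s'}$. Then so do the differences of the $\psi'$, first along edges and then in general, since the quotient graph is connected.
\end{proof}

The next result says that the width can only grow substantially at regular scales or near resonances. It is proved in the appendix.

\begin{prop}\label{irregular}
Given $k$, $\theta>0$ and a sequence $(A_j)_{j\ge0}$, there is $L$ with the following property. Suppose that $s\ge s_*+L$ is not $L$-regular, and that $\la_{s+j}\le A_j$ for $0\le j\le L$. Then $\De_{s+j}\le2^{\theta j}\De_s$ for some $1\le j\le L$.
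\end{prop}

\section{Gap estimates}

\begin{lemma}[Charge Lemma]\label{charge}
Let $I\subset I'$ be intervals, with no saddle at the heights of the ends of $I$. Every finitely supported complex function $\chi$ on the vertices of $\Ga(I')$ satisfies
$$\Big|\sum_{z(P)\in I}\eps(P)\chi(P)\Big|\le2\sum_{\text{edges }PP'}|\chi(P)-\chi(P')|.$$
\end{lemma}

\begin{proof}
By decomposing into level sets, it suffices to prove this with constant $1$ for the indicator of a finite set $V$. Let $b$ be the number of edges leaving $V$.

At a regular level $\zeta\in I'$, a vertex $P$ joins its two black corners by a black bridge exactly when $\eps(P)(z(P)-\zeta)>0$. Consider the graph whose nodes are the black faces with a corner at a vertex of $V$, and whose links are the bridges at vertices of $V$. It is a forest, since a cycle would surround white points and so produce a closed curve. Each of its components contains a face with a vertex outside $V$, since otherwise it would be a bounded black region of the section. There are at most $b$ such faces.

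So the number of bridges lies between the number of nodes and that number minus $b$. As $\zeta$ crosses $I$, the number of bridges drops by the total charge of the vertices of $V$ with height in $I$.
\end{proof}

\begin{definition}[Separation]
An $L$-regular scale $s$ is \emph{$K$-separated} if no pair $v$ of distinct saddles satisfies
$$|x(v)|\le K^{-9/10}\De_s,\qquad|\eta_s(v)|\le K^{11/10},\qquad|z(v)|\le K^{-9/10}w_s .$$
\end{definition}

\begin{lemma}[Gap Lemma]\label{gap}
Given $L$, for every large $K$ there is $m$ with the following property. If $s$ is $L$-regular and $K$-separated for $t$, and $\De_s$ is large enough, then $J_s(t)$ contains a dyadic interval of length $2^{-d_s-m}$ disjoint from $E$.
\end{lemma}

\begin{proof}
Constants may depend on $L$. Write $\Phi_s=(\hat x,\eta,\hat z)$ and $e(u)=e^{2\pi iu}$. Parametrise $J_s(t)$ by $\tau=(t'-t)\De_s/w_s$, which ranges over an interval $\mathcal J\subset[-1,1]$ of length $\gtrsim1$. Let $\Lambda$ be the image of $\ZZ^3$ under the linear part of $\Phi_s$. For $\omega$ in the dual lattice $\Lambda^*$ put
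$$\sigma(\omega)=\sum_{i=1}^k\eps(P_i)\,e(\omega\cdot\Phi_s(P_i)).$$

We first show that if $t'\in E\cap J_s(t)$, $K\le\omega_3\le2K$ and $|\sigma(\omega)|\ge1$, then
\begin{equation}\label{euler}
K^{-1}\lesssim|\omega_2|+|\omega_1-\tau\omega_3|.
\end{equation}
Apply Lemma \ref{charge} at $t'$, with $|I'|=2w_s$ and $|I|=w_s/(2\omega_3)$. By Lemma \ref{persist}, \eqref{count} and (R1), $\Phi_s$ changes by $\lesssim1$ along each edge of $\Ga_{t'}(I')$. Take
$$\chi=e\big((\omega_1-\tau\omega_3)\hat x+\omega_2\eta\big)\,\rho(\hat x/R,\eta/R),$$
where $\rho\ge0$ is a fixed Lipschitz bump function and $R\to\infty$. The right side of Lemma \ref{charge} is $\lesssim R^2(|\omega_2|+|\omega_1-\tau\omega_3|)+R$.

On the orbit of $P_i$, the exponential factor equals $e(\omega\cdot\Phi_s(P_i))\,e(-\omega_3(\hat z+\tau\hat x))$. Here $\hat z+\tau\hat x$ is the height for $t'$ divided by $w_s$, up to an error $O(1/\De_s)$. These heights are uniformly distributed, by (E1) at $t'$, and $\Lambda$ is unimodular. So the left side is asymptotic to
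$$R^2\int\rho\;\cdot\;\frac{|\sigma(\omega)|+O(K/\De_s)}{\pi\omega_3}.$$
This proves \eqref{euler}.

Next we find a suitable $\omega$. Let $c_1$ be small compared with the constant in \eqref{euler}. Choose a nonzero smooth $\varphi_0\ge0$, from a finite list, supported where $1\le u_3\le2$, $|u_2|\le c_1$ and $u_1/u_3$ lies in the middle half of $\mathcal J$. Put $\varphi(\omega)=\varphi_0(\omega_1/K,K\omega_2,\omega_3/K)$. Poisson summation gives
$$\sum_{\omega\in\Lambda^*}\varphi(\omega)|\sigma(\omega)|^2=K\sum_{v=(P,P')}\eps(P)\eps(P')\,\widehat\varphi_0\big(K\hat x(v),\eta(v)/K,K\hat z(v)\big).$$
The $k$ pairs with $P=P'$ contribute $kK\widehat\varphi_0(0)$. For every other pair the argument of $\widehat\varphi_0$ has length at least $K^{1/10}$, by separation, and at least $|\Phi_s(v)|/K$. By rapid decay these pairs contribute $o(K)$. In the same way $\sum\varphi(\omega)=K\widehat\varphi_0(0)+o(K)$.

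As $k\ge2$, some $\omega$ in the support of $\varphi$ has $|\sigma(\omega)|\ge1$. For this $\omega$, \eqref{euler} forces $|\tau-\omega_1/\omega_3|\gtrsim K^{-2}$ whenever $t'\in E$.
\end{proof}

\section{Cover estimates}

The two lemmas in this section concern subsets of a bounded interval.

\begin{lemma}[Block Lemma]\label{block}
For each $\theta\in(0,1)$ there is $\ell_0$ with the following property. For each dyadic interval $J$ and each $\ell\ge\ell_0$, let $A(J,\ell)$ be a union of at most $2^{19\ell/20}$ dyadic subintervals of length $2^{-\ell}|J|$. Call $[d,d+\ell]$ a \emph{block} of $t$ if $t\in A(J,\ell)$ for some $J$ of length $2^{-d}$.

Then, for all $t$ outside a set of dimension at most $1-\theta/1200$, the tenfold concentric enlargements of the blocks of $t$ cover at most $\theta N$ of $[0,N]$ for all large $N$.
\end{lemma}

\begin{proof}
Suppose they cover more. Then we can choose finitely many disjoint enlargements, each meeting $[0,N]$, of total length at least $\theta N/2$. The corresponding blocks are disjoint and have total length $\ell'\ge\theta N/20$. They lie in $[0,N']$, where $N'=\lfloor30\ell'/\theta\rfloor\ge N$.

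For a given set of block positions, $t$ lies in one of $O(2^{N'-\ell'/20})$ dyadic intervals of length $2^{-N'}$, and $\ell'/20\ge\theta N'/600$. If $\ell_0$ is large, there are at most $2^{\theta N'/1200}$ sets of positions. An exceptional $t$ lies in these covers for infinitely many $N'$.
\end{proof}

The second lemma is the usual dimension bound for mean porous sets.

\begin{lemma}[Porosity Lemma]\label{porous}
Given $\delta>0$ and $m$, there is $\kappa>0$ such that the following set has dimension at most $1-\kappa$. It consists of those $t\in E$ for which, for infinitely many $N$, at least $\delta N$ integers $d\le N$ have this property: the dyadic interval of length $2^{-d}$ about $t$ contains one of length $2^{-d-m}$ missing $E$.
\end{lemma}

\begin{proof}
For each residue class modulo $m$, define a measure by descending $m$ dyadic generations at a time and sharing the mass equally among the intervals that meet $E$. For one of these measures and infinitely many $N$, the interval of length about $2^{-N}$ containing $t$ has mass at least a constant times $2^{-N}(1-2^{-m})^{-\delta N/m}$. The bound follows.
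\end{proof}

\section{Bounds on a line}

We consider two conditions on $t\in E$.
\begin{enumerate}
\item[(D)] For each $B$, all but finitely many pairs $v$ of distinct saddles with $|x(v)|\le B$ satisfy $|z(v)|\ge(1+|y(v)|)^{-21/20}$.
\item[(G)] $\De_T\ge2^{T/4}$ for infinitely many $T$.
\end{enumerate}

\begin{prop}\label{line}
There is $\kappa'=\kappa'(k)>0$ such that, on every line, the set of $t\in E$ satisfying (D) and (G) has dimension at most $1-\kappa'$.
\end{prop}

We prove this in four steps. All the parameters chosen below depend only on $k$.

\subsection{Most growth occurs at regular scales}

Put $\theta=10^{-6}$, and take $\ell_0$ from Lemma \ref{block}, large compared with $m_0$ and $C$. Let $A(J,\ell)$ consist of the dyadic subintervals of length $2^{-\ell}|J|$ within distance $2^{m_0+1-\ell}|J|$ of $Z_J$. By Lemma \ref{resonance}, if $\ell=\lfloor\log\la_s\rfloor\ge\ell_0$ then $[d_s,d_s+\ell]$ is a block. Discard the exceptional set of Lemma \ref{block}.

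Call $s$ \emph{quiet} if $r_s$ lies in the threefold enlargement of no block. If $s$ is quiet, then
$$\log\la_{s+j}\le\max(\ell_0,\ d_{s+j}-r_s)+1\qquad(j\ge0).$$
With Lemma \ref{growth}, this gives inductively $\la_{s+j}\le A_j$ for a sequence $(A_j)$ depending only on $k$. Take $L$ from Proposition \ref{irregular}. Let $\calr$ be the set of quiet $L$-regular scales $s\ge s_*+L$. There is $A\ge1$ such that $g_s\le A$ on $\calr$.

If $s$ is not quiet, then $[r_s,r_{s+1}]$ lies in the tenfold enlargement of a block. By Lemma \ref{growth}, this is its own block when $\log\la_s\ge\ell_0$, and otherwise the block that prevents it from being quiet.

By (G), take a large $T_1$ with $\De_{T_1}\ge2^{T_1/4}$, and put $N=r_{T_1}$. Then $\log\De_{T_1}\ge N/5$ and $T_1\le4N/5$. The scales below $T_1$ that are not quiet contribute at most $\theta N$ to $\sum g_s$. The quiet irregular scales can be covered, from left to right, by disjoint windows $[s,s+j)$ given by Proposition \ref{irregular}. These contribute at most $\theta(T_1+L)$. So for large $N$,
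\begin{equation}\label{bad}
\sum_{s<T_1,\ s\notin\calr}g_s\le3\theta N .
\end{equation}

\subsection{Record times}

We use the argument of Pliss \cite{pliss}. Put $a_s=g_s-\frac1{10}$ for $s\in\calr$, and $a_s=-1000g_s-\frac1{10}$ otherwise. By \eqref{bad}, $\sum_{s<T_1}a_s\ge N/10$. Call $T$ a \emph{record} if $\sum_{s\le i\le T}a_i>0$ for all $s_*\le s\le T$. Since $a_s\le A$, there are at least $N/(10A)$ records below $T_1$.

From now on implied constants may depend on $L$ and $A$. Let $T$ be a record, let $s\le T$, and put $X=\De_T/\De_s$. Then $T\in\calr$, and the defining inequality gives
\begin{equation}\label{record}
X\gtrsim2^{(T-s)/10},\qquad \De_{i'}/\De_i\lesssim X^{1/1000}
\end{equation}
for any consecutive elements $i<i'$ of $\calr\cap[s,T]$.

\subsection{Most records are separated}

Let $K$ be large. Suppose that a large record $T$ is not $K$-separated, and let $v$ be an offending pair. Let $s$ be the last element of $\calr\cap[s_*,T]$ with $\De_s\le|x(v)|$. If there is none, let $s=\min\calr$. Put $j=T-s$ and $X=\De_T/\De_s$.

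Every later $i'\in\calr\cap[s,T]$ has $|x(v)|\le\De_{i'}$ and $|z(v)|\le w_{i'}$. So we may sum Lemma \ref{compare} over consecutive elements of $\calr$. Using \eqref{record}, $\Psi_T\lesssim\Psi_{i'}$ and $\Psi_s/\Psi_T=2^j/X$, we obtain
\begin{equation}\label{drift}
|\eta_s(v)|\lesssim\frac{2^j}X\big(K^{11/10}+jX^{1/1000}\big).
\end{equation}

Suppose first that $|x(v)|<\De_s$. Then $s=\min\calr$ does not depend on $T$, so $x(v)$ is bounded. By \eqref{record} and \eqref{drift}, $|y(v)|\le2^{0.91T}$ for large $T$. As $0<|z(v)|\le2^{-T}$, this contradicts (D).

Hence $|x(v)|\ge\De_s$, and so $X\ge K^{9/10}$. Also $X\lesssim2^j$ by Lemma \ref{compare}. Define
$$X_j=\max(K^{9/10},2^{j/10}),\quad G=2^{j/1000},\quad\rho=\frac{2^jK^{11/10}jG}{X_j},\quad\ell=j+\lfloor\tfrac9{10}\log K\rfloor .$$
Then $\rho\gtrsim G$, and
$$\De_s\le|x(v)|\lesssim G\De_s,\qquad|\eta_s(v)|\lesssim\rho,\qquad|z(v)|\le2^{-\ell}w_s .$$

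We now show that this confines $t$ to a small subset of $J=J_s(t)$. By \eqref{sync}, at most two values of $s$ occur for a given $J$. For each, fix one $t^*$ for which $s$ is $L$-regular and $J_s(t^*)=J$. Let $\Phi^*$ be its coordinates. The widths $\De_s(t)$ and $\De_s(t^*)$ agree up to a factor $2$.

The pair $v$ is joined by $\lesssim\rho$ edges of scale $2w_s$ for $t$. By Lemma \ref{persist}, \eqref{count} and (R1), $\Phi^*$ changes by $\lesssim1$ along each of them. So $\Phi^*(v)$ lies in a box with sides $\lesssim G$, $\rho$, $G$. This box depends only on $(J,s,\ell)$ and contains $\lesssim G^2\rho$ pairs.

Consider any pair in the box with $|x(v)|\ge\De_s(t^*)/4$. Its height difference has derivative $\gtrsim\De_s$ in modulus on $J$, by the choice of $C_0$. So it is at most $2^{-\ell}w_s$ only on an interval of length $\lesssim2^{-\ell}|J|$. Cover all these intervals by dyadic ones of length $2^{-\ell}|J|$, and call the union $A'(J,\ell)$. The number of intervals is
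$$\lesssim G^2\rho\lesssim2^\ell K^{1/5}jG^3X_j^{-1}\lesssim2^\ell X_j^{-2/3}.$$
Since $\ell\le11\log X_j$, this is at most $2^{19\ell/20}$ when $K$ is large.

Thus $[d_s,d_s+\ell]$ is a block of $t$ for the family $A'$, and $\ell\ge\lfloor\frac9{10}\log K\rfloor$. Its tenfold enlargement contains $r_T=r_s+j+\log X$, because $\log X\le j+O(1)$.

\subsection{Conclusion}

Choose $K$ so large that Lemma \ref{gap} applies, and that Lemma \ref{block} applies to $A'$ with $1/(100A)$ in place of $\theta$. Discard the resulting exceptional set.

The numbers $r_T$ are $1$-separated. So at most $N/(50A)+O(1)$ records below $T_1$ fail to be $K$-separated. Also $\De_T\to\infty$, by (G). Hence Lemma \ref{gap} applies at $N/(20A)$ or more records, and gives gaps at that many distinct depths $d_T\le N+m_0+1$. This holds for infinitely many $N$. Lemma \ref{porous} completes the proof of Proposition \ref{line}. \qed

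\section{From lines to the plane}

We use Marstrand's slicing theorem in the following form \cite[Theorems 9.7 and 10.7]{mat}. Let $\nu$ be a compactly supported measure on $\RR^2$ with finite $\alpha$-energy, where $\alpha>1$. Then, for almost every direction, $\nu$-almost all of its conditional measures on the lines in that direction have finite $(\alpha-1)$-energy.

\begin{proof}[Proof of Theorem \ref{long}]
For a pair $v$ of saddles at distance about $R$, the gradient of $z_h(v)$ in $h$ is their horizontal displacement, up to a bounded error. So if $R$ is large, the set where $|z_h(v)|\le R^{-\beta}$ is covered by $O(R^{1+\beta})$ balls of radius $R^{-1-\beta}$.

For fixed $\xi$ and $B$ there are $O(R^2)$ relevant pairs with $|x(v)|\le B$. Hence (D) fails on a set of dimension at most $1+40/41<1.98$. Similarly, outside a set of dimension at most $7/4$,
\begin{equation}\label{dioph}
|z_h(n)|\ge|n|^{-3}\quad\text{for all but finitely many }n\in\ZZ^3 .
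\end{equation}

Let $h\in E$ satisfy \eqref{dioph}. Within $4k+1$ edges of scale $w$, a leaf enters two saddles of the same orbit along the same separatrix. They differ by some $n\ne0$ with $|z(n)|\le w$, and $|x(n)|\lesssim\De(w)$ for every choice of $\xi$. For small $w$, \eqref{dioph} gives $|n|\ge w^{-1/3}$. So (G) holds for at least one of any two non-parallel directions $\xi$. Thus it fails for at most one pair $\pm\xi$.

Suppose that $\dim_HE>\alpha>\max(1.98,\,2-\kappa')$. By Frostman's lemma, $E$ carries a measure $\nu$ of finite $\alpha$-energy. By the above and Fubini's theorem, for almost every $\xi$ both (D) and (G) hold $\nu$-almost everywhere. By the slicing theorem, the points of $E$ satisfying them meet some line in a set of dimension at least $\alpha-1>1-\kappa'$. This contradicts Proposition \ref{line}.
\end{proof}

\begin{rem}
The constant $\kappa(g)$ is not explicit, because Proposition \ref{irregular} is proved by compactness. Smoothness is used to ensure that, for most directions, saddles of opposite charge have different heights. For this reason we do not treat polyhedra, or the non-simple pairs omitted from Theorem \ref{functions}.
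\end{rem}

\appendix
\section{Proof of Proposition \ref{irregular}}

Suppose the proposition fails. Take a counterexample for each $L$; the family may vary with $L$. We take all limits along a fixed non-principal ultrafilter. The words \emph{bounded} and \emph{negligible} refer to this limit, with heights measured in units of $w_s$ and $x$ in units of $\De_s$. By Lemma \ref{growth}, $\De_{s+j}/\De_s$ is bounded for each $j$. We get a contradiction if its limit is bounded independently of $j$.

\subsection*{Deep periods}

Call a period of scale $w_{s+j}$, for some fixed $j$, \emph{deep} if its height is negligible. It is then a period at every later fixed scale. By Lemma \ref{overlap}(b), deep periods have at most $C$ directions.

If there are any, replace $s$ by $s+j_0$, where $j_0\ge1$ is so large that all these directions occur at that scale. The bound on $\la_{s+j_0-1}$ then gives $B$ such that
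\begin{equation}\label{slope}
|x(n)|\le B|z(n)|\quad\text{for every deep period }n .
\end{equation}
Normalise so that $w_s=\De_s=1$.

Say that an arc of a section \emph{returns} by $n\ne0$ if it passes saddles $Q$ and $Q+n$, entering both along the same separatrix. The return is \emph{deep} if $z(n)$ is negligible. An arc with no deep return passes boundedly many saddles within any fixed height of it.

\begin{lemma}\label{arc}
There is $B'$ such that every arc with no deep return has $x$-extent at most $B'$.
\end{lemma}

We first deduce the proposition. Let $\gamma$ be an edge of scale $2^{-j}$, drawn at its middle level. If it has no deep return, Lemma \ref{arc} applies.

Otherwise the saddle-free band around $\gamma$ overlaps itself in $S$ by a negligible vertical shift. Choose a translation structure on $S$ with our foliation as the horizontal one. Then the band contains closed geodesics, and $\gamma$ spirals in a flat cylinder. So $\gamma$ consists of $N\ge1$ turns and part of another, each displaced from the last by the class $n$ of the core curve. The deep return is a multiple of $n$, so $n$ is a deep period. An arc shorter than one turn has no deep return. Hence $\gamma$ has $x$-extent $\lesssim B'+N|x(n)|$.

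If $N|z(n)|\le10$, then $N|x(n)|\le10B$ by \eqref{slope}. If not, the middle half of the turns lies at height more than $2$ from the boundary of the cylinder. It then lies within one edge of scale $1$, so $N|x(n)|\lesssim1$. In all cases the bound is independent of $j$, as required.

\subsection*{Proof of Lemma \ref{arc}}

Call an edge type of scale $1$ \emph{long} if it passes unboundedly many saddles within some fixed height. A long edge has a deep return, so the faces beside it have a deep period. Consider the finite graph whose vertices are the orbits of saddles and whose edges are the types that are not long.

Let $\gamma$ be an arc with no deep return, at level $0$ say. Its complete edges of scale $1$ form a walk of bounded length in one component $G$ of this graph. Let $Z_G\subset\RR$ be the group of limiting heights of closed walks in $G$. There are finitely many components, so it suffices to bound the extent in terms of $G$.

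\medskip\noindent\emph{Case 1: $Z_G$ is discrete.} The vertices on $\gamma$ have heights in $[-\frac12,\frac12]$. So the triple (orbit, incoming separatrix, limiting height) takes a number of values bounded in terms of $G$. No value is repeated, since $\gamma$ has no deep return. This bounds the number of edges, and hence the extent.

\medskip\noindent\emph{Case 2: $Z_G$ is dense and there is no deep period.} Then $s$ was not replaced, and it is $D$-untwisted for some fixed $D$. It is not $L$-regular, and $L\to\infty$. So by Lemma \ref{basis} the functionals $x$ and $z$ are proportional in the limit, on the basis given there. As $Z_G\ne0$, we have $x=\alpha z$ for some real $\alpha$.

Two vertices of $\Ga([-1,1])$ on $\gamma$ in the same orbit differ by a bounded lattice vector. So their $x$-coordinates differ by at most $2|\alpha|$ in the limit. Jumping within orbits as in Lemma \ref{growth}, the extent is $\lesssim1+|\alpha|$.

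\medskip\noindent\emph{Case 3: $Z_G$ is dense and there is a deep period.} We use a trifurcation argument in the spirit of Burton and Keane \cite{bk}. Either $G$ is incident to a long edge or it contains every orbit. In both cases there is a face $F$ of scale $1$, with a deep period $n$, that has a vertex in $G$.

Call a lattice translate of $F$ \emph{central} if its interval of heights contains $[-\frac13,\frac13]$. Since $Z_G$ is dense, there is $R=R(G)$ such that every vertex of $\gamma$ is joined to a vertex of a central translate by at most $R$ edges of $G$. These edges are not long. So we can draw each such path as a walk of bounded length in a single graph $\Ga(I^+)$, with $I^+$ bounded.

For $\beta\in(\frac18,\frac14)$, a \emph{barrier} is a face of $\Ga([-\beta,\beta])$ that contains a central translate. Barriers are disjoint from each other and from $\gamma$. By Lemma \ref{growth}, their $x$-extent is at most some $B''$ independent of $\gamma$ and $\beta$.

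Barriers grow as $\beta$ decreases, so each corner lies in a barrier for $\beta$ below some threshold. Choose $\beta$ different from the limiting thresholds of the corners, and from the moduli of the limiting heights, of the finitely many vertices on our walks. For fixed $i$, translation by $in$ changes heights negligibly, and it moves a central translate to a face joined to it by a chain of overlaps. So each of these corners lies in a barrier if and only if its translate by $in$ does, and the barrier is then the same.

Suppose the extent of $\gamma$ exceeds $10(R+B''+1)$. Choose three vertices on $\gamma$ whose $x$-coordinates differ pairwise by more than $2R+B''+2$. Follow their walks until each first meets a barrier. This gives three distinct barriers. The three stopped walks and the part of $\gamma$ between them form a connected set $Y$, which touches these barriers and does not cross any barrier.

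By the choice of $\beta$, each $Y+in$ with $i$ fixed has the same properties, with the same three barriers. The set $Y$ passes boundedly many vertices of $\Ga(I^{++})$, where $I^{++}$ is slightly larger than $I^+$. So we can choose $i$ such that neither $in$ nor $2in$ is a difference of two of these vertices. Then $Y$, $Y+in$ and $Y+2in$ are disjoint. Together with the three barriers they realise $K_{3,3}$ as a minor in the plane, which is impossible. \qed

\end{document}
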